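# Real representations and persistent taut foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a hyperbolic integral homology solid torus. Suppose $\pi_1(M)$ has one nonabelian representation into $\widetilde{PSL}_2(\mathbb R)$ whose peripheral translation numbers vanish. We prove that every Dehn filling of $M$, with at most one exception, carries a coorientable taut foliation. The result extends to lifted circle actions with amenable point stabilizers. The action orders the cusps of a cover of $M$, and we realize the cuts of this order by canonical minimizing normal surfaces. These form a lamination of $M$ which avoids the boundary and has taut complement. We give applications to genus-one Seifert surfaces, not necessarily free, and to fibered knots.

## 1. Introduction

We show that a single real representation of a knot group can produce taut foliations on all nontrivial surgeries at once. The representations in question are those on the zero-sheet $H_{0,0}(M)$ of the holonomy extension locus.

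The L-space conjecture [BGW, Ju] predicts that three properties of an irreducible rational homology sphere are equivalent: having a left-orderable fundamental group, having a coorientable taut foliation, and not being an L-space. For a hyperbolic knot without nontrivial L-space surgeries, it therefore predicts a taut foliation on every nontrivial surgery.

Such foliations have been found for many fibered knots by Roberts [Ro], for further classes by Delman–Roberts [DR], and for many census knots by Dunfield [Du]. These constructions start from an explicit surface or triangulation. For a general knot, Li–Roberts [LR] obtain an interval of slopes around zero. The passage from group actions to foliations is known for graph manifolds [BC1] and in Heegaard genus two [Li]. In general, Baik–Hensel–Wu [BHW] obtain singular foliations from orders.

On the side of orderability, Culler–Dunfield [CuD] and Gao [Gao] use arcs of real representations to order intervals of fillings. Wang [Wa] constructs such an arc in $H_{0,0}(M)$ from a free genus-one Seifert surface. He obtains a one-sided interval of slopes at zero, and asks how far it extends. For foliations, we show that any one point of his arc already gives every slope but one.

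Let $M$ be an integral homology solid torus with meridian–longitude basis $(\mu,\ell)$ and Dehn fillings $M(r)$. Foliations are of class $C^0$. We use the terminology of [DR].

**Definition 1.1.** $M$ is *persistently foliar* if, for every $r\in\mathbb Q\cup\{\infty\}$ with at most one exception, $M(r)$ has a coorientable taut foliation transverse to the core of the filling.

**Theorem 1.2.** *Let $M$ be an integral homology solid torus whose interior is hyperbolic of finite volume. Suppose that $\rho:\pi_1(M)\to\widetilde{PSL}_2(\mathbb R)$ has nonabelian image and that*
$$\operatorname{trans}(\rho(\mu))=\operatorname{trans}(\rho(\ell))=0 .$$
*Then $M$ is persistently foliar.*

No smoothness, rigidity or deformation of $\rho$ is required. Theorem 4.1 gives the same conclusion for more general actions on the line.

A manifold with a coorientable taut foliation is not an L-space [OS, Bo, KR]. If it is an integral homology sphere, its group is left-orderable [CaD, BH]. Hence:

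**Corollary 1.3.** *Under the hypotheses of Theorem 1.2 or Theorem 4.1, at most one filling of $M$ is an L-space, and at most one integral homology sphere filling fails to be left-orderable. For a knot in $S^3$, every nontrivial surgery has a coorientable taut foliation, and every $1/n$-surgery with $n\ne0$ is left-orderable. In particular, the zero-sheet of a hyperbolic L-space knot is realized only by abelian representations.*

Boyer–Clay [BC2] conjecture that if $M$ has two L-space fillings, then any action on the line with a peripheral fixed point has a global fixed point. Corollary 1.3 confirms this for the manifolds and actions of Theorem 4.1. Actions with peripheral fixed points also appear, for another purpose, in [PF]. We do not prove left-orderability for general slopes.

The action assigns a real value to each cusp of a cover of $M$. For each $t$ we separate the cusps above $t$ from those below by a surface minimizing (weight) $-\,m\chi$. Two difficulties arise.

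First, these surfaces must be nested, and the usual cut-and-paste argument fails when it creates spheres. We avoid this by induction on $m$, using the solutions at one stage as obstacles for the next.

Second, the surfaces might be stopped by the obstacles, or collapse onto the cusps. Amenability gives an inequality for each gap in the family. These inequalities sum to an identity, which excludes both possibilities.

For large $m$ the gaps are taut sutured manifolds, and Gabai's Dehn filling theorem applies. The exchange arguments follow the theory of least area surfaces [FHS, JR1]. The use of a least minimizer to obtain equivariance is modeled on [CL].

### 1.1. Outline of the paper

Section 2 collects facts about normal surfaces and sutured manifolds. Section 3 solves the obstacle problem for one surface. Section 4 assembles the solutions and proves Theorem 1.2. Section 5 gives applications and questions.

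## 2. Background

### 2.1. Normal surfaces

The map $H_1(M;\mathbb Z/2)\to H_1(M,\partial M;\mathbb Z/2)$ is zero. So the interior of $M$ has an ideal triangulation with a strict angle structure [HRS, Theorem 1.1], which we fix. Let $X$ be a regular cover of the interior with left-orderable deck group $\Gamma$, and let $\beta\subset X$ be the union of the edges. Distance between tetrahedra is measured by chains in which consecutive tetrahedra share an edge.

Surfaces are in general position and meet each tetrahedron in a compact set. An *isotopy* is an ambient isotopy which preserves $\beta$ and is normal outside a compact set. The image of a set under an isotopy is a *copy* of it.

For a compact surface $F$, let $w(F)$ be the vector of its intersection numbers with the edges, and let the *weight* $|F|$ be their sum. Since $\Gamma$ acts freely on the edges, they have an invariant total order. We compare weight vectors first by their sums, and then at the highest edge where they differ. This total order is additive and $\Gamma$-invariant.

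We use the following standard facts; see [JR2] for normalization and barriers.

**(N1)** A normal surface is determined up to normal isotopy by its intersection numbers with the edges. It cuts each tetrahedron into *pieces*. All but at most six of these are *prisms* between parallel normal discs.

**(N2)** The angle structure gives each normal disc $d$ an area $a(d)$, zero for triangles and positive for quadrilaterals, with $-\chi=\sum a(d)$ on closed normal surfaces. So there are no normal spheres, and normal tori are vertex links.

**(N3)** A surface can be normalized by isotopies, surgeries along discs of weight zero, and deletions of components lying in balls. The discs avoid any normal surface or normal lamination disjoint from it.

**(N4)** No component of a normal surface lies in a ball. Otherwise, normalizing the boundary of the ball in the complement of that component would give a normal sphere.

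**(N5)** If $\Sigma$ is normal, then $\Sigma\setminus\beta$ is $\pi_1$-injective in $X\setminus\beta$. Indeed, its dual graph immerses in the dual graph of the triangulation.

A disc of bounded weight in a normal surface lies within bounded distance of its boundary. We use this when passing to limits. There is also an isoperimetric bound.

**Lemma 2.1.** *Let $F$ be a compact connected planar subsurface of a normal surface, null-homotopic in $M$. Then $|F|$ is bounded in terms of the number of components of $\partial F$ and the number of times $\partial F$ crosses faces.*

*Proof.* Lift to the universal cover. Gauss–Bonnet bounds the number of quadrilaterals in $F$. Remove them, together with the normal discs meeting $\partial F$. What remains is a union of triangles which immerses in the cusp planes and has bounded perimeter. The planar isoperimetric inequality bounds its area. ∎

### 2.2. Regions

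A *region* is a codimension-zero submanifold $A\subset X$, closed as a subset, whose frontier $\partial A$ is normal outside a compact set and has no component in a ball. The closure $A^c$ of its complement is also a region. We call $A$ *normal* if $\partial A$ is normal. Nested regions have disjoint frontiers unless stated otherwise.

After any cut-and-paste operation we *clean* the result by deleting the frontier components that lie in balls. Cleaning preserves the properties of containing a given region and of being contained in one.

A normal region is *reduced* if no component of $A$ or $A^c$ consists entirely of prisms. For reduced regions, write $A\preceq B$ if some copy of $B$ contains $A$.

**Lemma 2.2.** *Suppose $A\preceq B$. Then all copies of $B$ containing $A$ are isotopic rel $A$, and one of them is normal. In particular, nested copies of the same reduced region differ by a collar, and $\preceq$ is a partial order on isotopy classes.*

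*Proof.* By (N5), weight-zero surgeries on a copy of $\partial B$ are isotopies. So we can normalize it by an isotopy rel $A$. The surface $\partial A\cup\partial B$ is then determined by (N1), and it remains to decide which components belong to $\partial A$. Neither frontier has two parallel components, since the regions are reduced. If a component occurs in both frontiers, the inclusion $A\subset B$ determines the order of its two copies.

Taking $B=A$ gives the statement about collars. If $A\preceq B\preceq A$, then $\partial B$ lies in such a collar, and since $B$ is reduced it is a copy of $A$. ∎

A *segment* of a normal region is an arc of an edge between consecutive points of the frontier. It is *thin* if all the pieces around it are prisms. Two segments are *adjacent* if they are opposite sides of a rectangle cut from a face by the frontier. A *clump* is a maximal set of thin segments connected by adjacency. Each clump lies in $A$ or in $A^c$.

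The next lemma is a form of Kneser's argument.

**Lemma 2.3.** *Let $A_1\supset\dots\supset A_r$ be reduced normal regions whose clumps have at most $k$ segments. Cut a tetrahedron along all their frontiers. The number of resulting prisms with both discs on the same $\partial A_i$ is bounded in terms of $k$ alone.*

*Proof.* Start at a segment of such a prism and pass to adjacent segments. No other frontier meets these segments. Since $A_i$ is reduced, within $k$ steps we reach a segment that is not thin. It lies in a piece which is not a prism. There are at most six such pieces per tetrahedron, and each step can be reversed in boundedly many ways. ∎

### 2.3. Sutured manifolds

A sutured manifold $(W,\gamma)$ is *taut* if it is irreducible and $R_\pm$ are incompressible and norm-minimizing in $H_2(W,\gamma)$. Call a cooriented foliation of $W$ *adapted* if:

- it is tangent to $R_\pm$ and transverse to $\gamma$;
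- it is a suspension on each annulus of $\gamma$;
- each leaf meets a closed transversal or a transverse arc from $R_-$ to $R_+$.

Two tori are *I-cobordant* if they cobound a submanifold into whose first homology both inject.

**Theorem 2.4** (Gabai). *Let $(W,\gamma)$ be connected and taut, with $R_+$ and $R_-$ nonempty.*

*(a) $W$ has an adapted foliation.*

*(b) Let $P$ be a torus component of $\gamma$ such that every torus in $W$ which is I-cobordant to $P$ is parallel to $P$. Then all but at most one Dehn filling of $W$ along $P$ has an adapted foliation transverse to the core.*

Part (a) is [Ga1, Theorems 4.2 and 5.1]. Part (b) is [Ga2, Theorem 1.8], applied to the surface $R_+\cup R_-$ in the double of $W$ along that surface; see also [Ni, Theorem 2.8].

## 3. Minimizing regions

Fix an integer $m\ge1$. The *cost* of a compact surface is
$$c(F)=|F|-m\,\chi(F).$$
Differences of cost and of weight vectors make sense for regions which agree outside a compact set. The only closed connected surfaces of negative cost are spheres of weight less than $2m$. In their absence, cleaning does not increase cost.

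A disc is *light* if its weight is less than $m$. A *surgery disc* for $A$ is an embedded disc $D$ with $D\cap\partial A=\partial D$. If $D$ is light and $\partial D$ is essential in $\partial A$, surgery along $D$ lowers the cost. If $\partial D$ bounds a disc $E\subset\partial A$, then surgery and cleaning replace $E$ by $D$. We call this a *swap*.

**Definition 3.1.** A normal region $A$ is *tight* if the boundary of each light surgery disc $D$ bounds a disc $E\subset\partial A$ with $w(E)\le w(D)$, and if, in case of equality, the swap gives a copy of $A$.

A normal region $L$ is *$k$-convex* if the following holds for every region $Z\supset L$ and every surgery disc $D\subset Z$ for $Z$ with $|D|\le k$. There is a surgery disc $D^*\subset Z\setminus L$ with the same boundary, which either is isotopic to $D$ in $Z$ or has $w(D^*)<w(D)$.

**Definition 3.2.** An *obstacle pair* consists of reduced normal regions $L\subset H$ such that $L$ and $H^c$ are $(m-1)$-convex, and the clumps lying in $L$ or in $H^c$ have at most $m$ segments. A *minimizer* for $(L,H)$ is a normal region between $L$ and $H$ whose cost cannot be lowered by a compactly supported change between $L$ and $H$.

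**Lemma 3.3.** *A minimizer $A$ is reduced, and its clumps have at most $m$ segments.*

*Proof.* Suppose $m+1$ thin segments in $A$ are joined by a tree of rectangles. If $L$ met one of them, then $\partial L$ would run parallel to $\partial A$ around all of them, and $L$ would have too large a clump. So we may remove a neighborhood of the segments and rectangles from $A$. This lowers $\chi$ by $2$ and the weight by $2(m+1)$, so it lowers the cost, a contradiction.

A component of $A$ consisting of prisms is therefore compact. It misses $L$, because $L$ is reduced, and deleting it lowers the cost. The same arguments apply to $A^c$. ∎

By Lemma 2.2, being a minimizer does not depend on which copies of $L$ and $H$ are used.

**Lemma 3.4.** *Let surfaces $\Sigma,\Sigma'$ meet transversely in finitely many circles, one of which bounds a light disc in $\Sigma$ or $\Sigma'$. Suppose that for each innermost light disc $D\subset\Sigma'$, the circle $\partial D$ bounds a disc $E\subset\Sigma$ with $w(E)\le w(D)$. Then the minimum of $w$ over all discs in either surface bounded by these circles is attained by an innermost disc of $\Sigma$.*

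*Proof.* The minimum is attained by an innermost disc. If that disc lies in $\Sigma'$, pass to $E$, and then to an innermost disc in $E$. ∎

**Proposition 3.5.** *Every obstacle pair has a tight minimizer $A=A^-(L,H)$ with the following properties.*

*(a) If $A'$ is a tight minimizer for an obstacle pair $(L',H')$ with $L\preceq L'$ and $H\preceq H'$, then $A\preceq A'$.*

*(b) Suppose that the only components of $L$ coming within distance $m+2$ of $\partial A$ are cusp neighborhoods bounded by vertex links. Then $A$ is $m$-convex.*

By (a), $A^-(L,H)$ is the least tight minimizer, so it is canonical. Taking complements gives a greatest tight minimizer $A^+(L,H)$ with the symmetric properties.

*Proof.* **Step 1: a compact problem.** Let $L^+$ be $L$ together with a thin collar. Choose a compact subsurface $F\subset\partial L^+$ such that every compact component of $\partial L^+\setminus\operatorname{int}F$ is a closed surface.

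A *candidate* is a region $Z$ between $L$ and $H$ which agrees with $L^+$ outside a compact set, and whose frontier contains $\partial L^+\setminus F$. We call this the *fixed part* of $\partial Z$, and the rest the *free part*. Nested candidates share their fixed part. Write $w(Z)$ for the weight vector of the free part. By the choice of $F$, a disc in $\partial Z$ whose boundary is free lies in the free part.

The costs of candidates are integers bounded below. Call $Z$ *optimal* if its cost is least. Optimal candidates have bounded weight and bounded topology.

They also have only finitely many weight vectors. To see this, note that by optimality the weight-zero surgeries of (N3) are isotopies. So we may assume $Z$ is normal outside the tetrahedra meeting $\partial F$. The compact set between $F$ and the free part then meets boundedly many tetrahedra. Each of its components meets $F$, since otherwise it could be deleted. So it lies within bounded distance of $F$.

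Call an optimal $Z$ *stable* if, for each light surgery disc $D$ with free boundary, $\partial D$ bounds a disc $E\subset\partial Z$ with $w(E)\le w(D)$. If some disc violates this, convexity of the obstacles gives a violating disc in $H\setminus L$. By optimality, surgery along that disc is a swap which keeps the total weight and lowers $w(Z)$. So finitely many swaps make any optimal candidate stable.

If an optimal candidate $Y$ lies in a stable candidate $Z$, these swaps can be made inside $Z$. Indeed, by Lemma 3.4 a light disc crossing $\partial Z$ can be moved into $Z$ without increasing $w$, by repeatedly replacing a subdisc with an innermost disc of $\partial Z$.

**Step 2: a smallest solution.** We claim there is a stable $Z$ such that every stable candidate in $Z$ has weight vector $w(Z)$.

Otherwise there are stable candidates $Z_1\supset Z_2\supset\cdots$ with $w(Z_i)\ne w(Z_{i+1})$. Make their free parts disjoint by spreading their boundaries along $\partial F\times I$, and remove a neighborhood of $\beta$. This gives infinitely many disjoint incompressible surfaces of bounded topology in one compact irreducible manifold.

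By the Kneser–Haken finiteness theorem of Freedman–Freedman [FF], disjoint incompressible surfaces of bounded first Betti number, other than boundary-parallel discs and annuli, fall into boundedly many parallel families. Our disc and annulus components all meet $\partial F\times I$ and are nested along it, so the same holds for them.

Hence, for some $i$, the set $Z_i\setminus Z_{i+1}$ consists of products. A product with both ends on the same frontier could be cancelled, lowering the cost. So each product joins $\partial Z_i$ to $\partial Z_{i+1}$, and $w(Z_i)=w(Z_{i+1})$. This contradiction proves the claim.

Fix such a $Z$. By the last paragraph of Step 1:

**(∗)** Every optimal $Y\subset Z$ has the same total weight as $Z$, and $w(Y)\ge w(Z)$. Equality holds if $Y$ is stable.

**Step 3: comparison.** Let $A'$ be as in (a). We show that a copy of $A'$ contains an optimal candidate with weight vector $w(Z)$.

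By Lemma 2.2 we can arrange that $L^+\subset A'\subset H'$ and $H\subset H'$. Then $\partial A'$ meets $\partial Z$ in finitely many circles, all in the free part.

Suppose one of them bounds a light disc in either surface. Lemma 3.4 gives a disc of least $w$ which is innermost in $\partial Z$. By tightness, swapping $A'$ along it gives a copy of $A'$ with fewer circles. This copy still lies in $H'$ and contains $L$ and the fixed part. So we may assume that no circle bounds a light disc.

A sphere in the frontier of $Z\cap A'$ or $Z\cup A'$ contains two disjoint discs bounded by circles, so its weight is at least $2m$. Hence, after cleaning,
$$c(Z\cap A')-c(Z)\ \le\ c(A')-c(Z\cup A')\ \le\ 0 .$$
The last inequality holds because $A'$ is a minimizer. So $Z\cap A'$ is optimal.

Make it stable by swaps. As in Step 1, each disc used can be moved into $Z$, and then into $A'$. The second operation keeps it in $Z$, because a light disc of $\partial A'$ with boundary in $Z$ cannot meet $\partial Z$. We obtain a stable candidate in $Z\cap A'$, and (∗) applies.

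**Step 4: the limit.** Exhaust $\partial L^+$ by subsurfaces $F_j$, and let $Z_j$ be given by Step 2. The proofs of Lemmas 3.3 and 2.3 are local. So in each tetrahedron, for large $j$, the surface $\partial Z_j$ is normal and has boundedly many discs. After passing to a subsequence and applying normal isotopies, the $Z_j$ converge to a normal region $A$ between $L$ and $H$.

A compact change lowering the cost of $A$ would lower that of $Z_j$ for large $j$. So $A$ is a minimizer. Likewise, stability gives the inequality $w(E)\le w(D)$ of Definition 3.1.

If equality holds, then convexity lets us isotope $D$ into $H\setminus L$, since no disc with the same boundary has smaller $w$. The swapped region has the same cost and weights as $A$. By minimality it is normalized by isotopies, so by (N1) it is a copy of $A$. Thus $A$ is tight.

For (a), take the candidates from Step 3 together with the copies of $A'$ containing them. Normalize each pair on a large finite set of tetrahedra. There the candidate agrees with $A$, by (N1). Passing to a limit gives $A\preceq A'$.

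**Step 5: convexity.** Let $B\supset A$ be a region, and let $D\subset B$ be a surgery disc for $B$ with $|D|\le m$. Consider the surgery discs in $B$ with the same boundary that are isotopic to $D$ or have smaller $w$. Replace $D$ by one of these meeting $\partial A$ in the fewest circles. Suppose that some circles remain.

No circle bounds a disc in $\partial A$ of smaller $w$ than the subdisc it bounds in $D$ while being innermost in $\partial A$. Otherwise we could replace that subdisc.

Next, no circle bounds a light disc. Otherwise Lemma 3.4 and the previous remark show that the minimum of $w$ is attained by an innermost subdisc of $D$. By tightness, the swap along it gives a copy of $A$ in $B$, nested with $A$, which meets $D$ in fewer circles. Lemma 2.2 then gives an isotopy of $D$ in $B$ reducing the number of circles.

It follows that $|D|=m$ and that the circles are nested around all the points of $D\cap\beta$. Every disc of $\partial A$ bounded by a circle has $w\ge w(D)$. The set $D\cap A$ consists of annuli of weight zero and $\epsilon\in\{0,1\}$ discs of weight vector $w(D)$.

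Normalizing $D$ inside $A$ as in (N3), we may assume that each component of the intersection of $D\cap A$ with the 2-skeleton meets $\partial A$. Then $D\cap A$ lies within distance $m+2$ of $\partial A$. By the hypothesis of (b), we can isotope it off $L$.

For large $j$, remove a neighborhood of $D$ from $Z_j$. This adds $2\epsilon$ to $\chi$ and $2\epsilon\,w(D)$ to $w$, so it preserves the cost. Each new sphere contains two disjoint discs with $w\ge w(D)$. So the cleaned region $Y$ is optimal, and every deleted component has cost zero.

By (∗) the total weight is unchanged, so exactly $\epsilon$ spheres were deleted. Hence $w(Y)\le w(Z_j)$, and (∗) gives equality. As in Step 4, the same operation therefore turns $A$ into a copy of $A$ contained in $A\setminus D$. By Lemma 2.2, an isotopy supported near $A$ moves $D$ off $A$. This contradicts the choice of $D$, and proves (b). ∎

## 4. Equivariant families and taut foliations

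We now state and prove the general form of Theorem 1.2. Let $\mathrm{Homeo}_{\mathbb Z}(\mathbb R)$ be the group of homeomorphisms of the line commuting with $t\mapsto t+1$.

**Theorem 4.1.** *Let $M$ be an integral homology solid torus whose interior is hyperbolic of finite volume. Let $\rho:\pi_1(M)\to\mathrm{Homeo}_{\mathbb Z}(\mathbb R)$ have image $\Gamma$. Suppose that*

1. *some point of $\mathbb R$ is fixed by $\rho(\pi_1(\partial M))$ but not by $\Gamma$;*
2. *the stabilizer in $\Gamma$ of every point of $\mathbb R$ is amenable.*

*Then $M$ is persistently foliar.*

Let $X$ be the cover with deck group $\Gamma$. This group is left-orderable, hence torsion-free. The point in (1) defines an equivariant, nonconstant function $v$ from the cusps of $X$ to $\mathbb R$.

For a tetrahedron $\Delta$, let $h(\Delta)$ be the least value of $v$ at its vertices. The *height* of a pair $(t,\Delta)$ is $t-h(\Delta)$. It changes by less than $1$ under $\Gamma$, and by a bounded amount on passing to an adjacent tetrahedron.

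### 4.1. Families and their gaps

**Definition 4.2.** Let $T\subset\mathbb R$ be invariant under $\Gamma$ and under integer translations, with countable complement containing the values of $v$. A *family* consists of reduced normal regions $A_t$, for $t\in T$, given up to isotopy, such that:

- $\gamma A_t=A_{\gamma t}$ for $\gamma\in\Gamma$, and $A_t\preceq A_s$ for $s<t$;
- $A_t$ contains exactly the cusps with $v>t$;
- the clumps of the $A_t$ have bounded size;
- for some constant $D$, called the *width*, $A_t$ misses $\Delta$ when $(t,\Delta)$ has height above $D$, and contains $\Delta$ when it has height below $-D$.

By Lemma 2.2, any finitely many members of a family are nested in a unique way. For $s<t$, call a piece of $A_s\setminus A_t$ *regular* if it is a prism joining $\partial A_s$ to $\partial A_t$, and *singular* otherwise. Lemma 2.3 bounds the number of singular pieces in a tetrahedron for any finite chain of levels.

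So each tetrahedron has finitely many *critical levels*, between which all pieces are regular. We remove the critical levels and their integer translates from $T$. For every $b\in\mathbb R$, the one-sided limits $A_{b^+}\subset A_{b^-}$ exist. Put
$$V_b=\overline{A_{b^-}\setminus A_{b^+}} .$$
The total number of singular pieces of all the $V_b$ in one tetrahedron is bounded in terms of the clump size.

A *cluster* is a component $U$ of the union of the closed singular pieces of some $V_b$. There are finitely many $\Gamma$-orbits of clusters, and exactly one orbit contains cusps. The stabilizer $\Gamma_U$ fixes $b$.

Give each normal disc $d$ the positive cost
$$c(d)=m\,a(d)+\sum_e 1/\deg(e),$$
where the sum is over the edges at its corners. By (N2), these add up to the cost of a closed normal surface. The *imbalance* of a piece of $V_b$ is the cost of its discs on $\partial A_{b^+}$ minus the cost of its discs on $\partial A_{b^-}$. It is zero for regular pieces. Let $\Phi(U)$ be the sum of the imbalances of the pieces of $U/\Gamma_U$.

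In each tetrahedron the imbalances telescope. For $t\in T$,
$$\sum_{b>t}\big(\text{imbalance of }V_b\cap\Delta\big)=-c(\partial A_t\cap\Delta).\tag{1}$$
Taking $t$ very negative and summing over the tetrahedra of $M$ gives
$$\sum_{U\bmod\Gamma}\Phi(U)=0.\tag{2}$$

### 4.2. Removing the obstacles

Suppose we have families $F^-$ and $F^+$ with the following property.

**(I$_m$)** The regions $F_t^-$ and $(F_t^+)^c$ are $(m-1)$-convex. Their clumps have at most $m$ segments, and no component of their frontiers is a vertex link.

For $m=1$, take both families to consist of the regions whose frontier crosses once each edge with ends on opposite sides of $t$, and misses all other edges. These have no segments, and they are $0$-convex by (N5). Since $M$ has one cusp, a cusp of $X$ with a higher neighbor also has a lower neighbor, and conversely. So no vertex link occurs.

For an integer $n$, and small cusp neighborhoods $N(x)$, put
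$$L_t=F^-_{t+n}\ \cup\bigcup_{t<v(x)<t+n}N(x),\qquad H_t=F^+_{t-n}\ \setminus\bigcup_{t-n<v(x)<t}\operatorname{int}N(x).$$
When $n$ is large compared with the widths, $L_t\preceq H_t$. These regions are reduced because $F^\pm$ have no vertex links. Convexity persists, because a disc can first be isotoped off the $N(x)$. So $(L_t,H_t)$ is an obstacle pair, equivariant and monotone in $t$.

By Proposition 3.5 and Lemma 3.3, both $A^-(L_t,H_t)$ and $A^+(L_t,H_t)$ are families with clumps of size at most $m$. Let $A_t$ denote either one.

Say that the lower obstacle is *inactive* at $(b,\Delta)$ if $F^-_{t+n}$ misses $\Delta$ for $t$ near $b$. Say that the upper obstacle is inactive there if $F^+_{t-n}$ contains $\Delta$ for $t$ near $b$. An inactive obstacle places no restriction on compact changes, since the $N(x)$ can be shrunk.

The next lemma is the only place where amenability is used.

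**Lemma 4.3.** *Let $A$ be $A_{b^+}$ or $A_{b^-}$, and let $\Gamma'\le\Gamma$ fix $b$. Let $A'$ be a $\Gamma'$-invariant submanifold, with no sphere in its frontier, which agrees with $A$ outside a $\Gamma'$-cocompact polyhedron $Y$. Suppose that at level $b$ the lower obstacle is inactive along $A\setminus A'$ and the upper obstacle is inactive along $A'\setminus A$. Then the change $\delta$ in cost from $A$ to $A'$, computed in $Y/\Gamma'$, is nonnegative.*

*Proof.* Triangulate $Y$ invariantly, with $A\cap Y$ and $A'\cap Y$ as subcomplexes. Let $K$ be a finite fundamental domain. Choose Følner sets $\Omega_j\subset\Gamma'$, and put $K_j=\Omega_jK$.

For $t$ close enough to $b$ on the appropriate side, $A_t$ agrees with $A$ on a large neighborhood of $K_j$. Replace $A_t$ by $A'$ on $K_j$, and perturb to general position. This changes the cost by $\delta|\Omega_j|+o(|\Omega_j|)$.

A new sphere of weight less than $2m$ must pass within bounded distance of both $K_j$ and $Y\setminus K_j$, since otherwise it would be a component of $\partial A'$. So cleaning adds at most $o(|\Omega_j|)$ to the cost. Since $A_t$ is a minimizer, $\delta\ge0$. ∎

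Let $U\subset V_b$ be a cluster without cusps. Let $N(U)$ be a regular neighborhood of $U$ in $V_b$ whose frontier in $V_b$ is vertical in the regular prisms.

After tilting this vertical part, the frontier of $A_{b^+}\cup N(U)$ is normal. It has one disc in each regular prism, and it follows $\partial A_{b^-}$ in the pieces of $U$. So adding $N(U)$ to $A_{b^+}$ changes the cost by $-\Phi(U)$. Similarly, removing $N(U)$ from $A_{b^-}$ changes it by $\Phi(U)$. Lemma 4.3 gives
$$\begin{aligned}\Phi(U)&\ge0\quad\text{if the lower obstacle is inactive near }U,\\ \Phi(U)&\le0\quad\text{if the upper obstacle is inactive near }U.\end{aligned}\tag{3}$$

**Proposition 4.4.** *The width of the family $A_t$ is bounded independently of $n$, for large $n$. Moreover, for large $n$, no component of any $\partial A_{b^\pm}$ is a vertex link.*

*Proof.* The number of $\Gamma$-orbits of singular pieces is bounded independently of $n$. Clusters are connected, so the heights of the pieces in one orbit of clusters lie in an interval of bounded length. For the orbit containing the cusps, the heights themselves are bounded.

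So we can choose $s>0$, bounded independently of $n$, which exceeds the heights of the cusp clusters and lies in none of these intervals. We may assume $h(\Delta)+s\in T$ for a set of representatives $\Delta$ of the tetrahedra.

For large $n$, the lower obstacle is inactive near every cluster of height above $s$. By (3) and (1),
$$0\ \le\sum_{U\text{ above }s}\Phi(U)\ =\ -\sum_\Delta c\big(\partial A_{h(\Delta)+s}\cap\Delta\big).$$
Every normal disc has positive cost, so each $\partial A_{h(\Delta)+s}$ misses $\Delta$. The region $A_{h(\Delta)+s}$ contains no vertex of $\Delta$, so it misses $\Delta$ too. The symmetric argument applies to negative heights. This bounds the width.

For large $n$, both obstacles are therefore inactive within any prescribed distance of every $\partial A_t$ and every $V_b$. By (3), all clusters without cusps have $\Phi=0$. By (2), so do the clusters with cusps.

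Suppose the link of a cusp $x$ occurred as a frontier component. Then every corner at $x$ would be cut off by a normal triangle. The cluster containing $x$ would be a cusp neighborhood, with its whole frontier on one of $\partial A_{v(x)^\pm}$. It would have $\Phi\ne0$, a contradiction. ∎

For large $n$, Propositions 3.5(b) and 4.4 show that the families $A^-(L_t,H_t)$ and $A^+(L_t,H_t)$ satisfy (I$_{m+1}$). By induction, **for every $m$ there is a family of tight minimizers, without vertex links, whose obstacles are inactive near all frontiers and gaps.** Fix one such family for each $m$.

### 4.3. Tautness of the gaps

**Lemma 4.5.** *The number of singular pieces in a tetrahedron is bounded independently of $m$.*

*Proof.* At most six of them are not prisms. By the proof of Lemma 2.3, it suffices to bound the size of a clump $Q$ of $A_{b^\pm}$ which lies in $V_b$. Such a $Q$ is a finite clump of $A_t$ for some $t$ near $b$.

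Take the segments of $Q$, the rectangles between them, and the prisms they span. A regular neighborhood of these in $V_b$ is an $I$-bundle over a compact surface $B$.

A simple cycle of rectangles forms an annulus or a Möbius band. Surgery along it preserves $\chi$ and lowers the weight, so it must create a sphere. Hence it is an annulus, and one of its boundary curves bounds a disc in $\partial A_t$. This holds for every simple cycle. So the bundle is trivial, $B$ is null-homotopic in $M$, and the intersection form of $B$ vanishes. In particular, $B$ is planar.

The stabilizer of $Q$ is finite, hence trivial. So the segments of $Q$ lie in distinct $\Gamma$-orbits. Each rectangle leaving $Q$ ends on a piece which is not a prism, so there are boundedly many such rectangles. The curves $\partial B$ cross faces only in these rectangles, and each curve crosses at least one. Lemma 2.1 now bounds $Q$. ∎

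Double each critical level, and consider the surfaces $\partial A_{b^\pm}$ for all $b\in\mathbb R$. In each tetrahedron they form finitely many packets of parallel discs, each packet parametrized by a compact interval of the doubled line. We embed these ordered sets equivariantly in the edges and extend over the faces and tetrahedra.

The result descends to a cooriented normal lamination $\Lambda$ in the interior of $M$. Its complementary regions are covered by the components of the $V_b$. It is nonempty, because $v$ is nonconstant. It has no torus leaf, by (N2) and Proposition 4.4. No leaf lies in a ball, by (N4).

Let $W_0$ be the image of the neighborhoods $N(U)$ of all clusters, compactified by $\partial M$. The rest of the complementary regions is a product $J\times I$, where $J$ is a surface with compact boundary. We regard $W_0$ as a sutured manifold, with $R_\pm$ covered by subsurfaces of $\partial A_{b^\pm}$ and with $\gamma=(\partial J\times I)\cup\partial M$. Let $W_2$ be the union of $W_0$ and the compact components of $J\times I$ that meet it.

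**Proposition 4.6.** *For large $m$, every component of $W_2$ is taut and has $R_+$ and $R_-$ nonempty.*

*Proof.* By Lemmas 4.5 and 2.1, any disc in a leaf bounded by a curve of $\partial J\times\partial I$ has weight at most a constant $C$ independent of $m$. Let $W_1$ be the union of $W_0$ and the adjacent components of $J\times I$ whose base has weight at most $C$. Then:

**(∗∗)** No boundary curve of $R_\pm(W_1)$ bounds a disc in its leaf on the side away from $R_\pm(W_1)$.

A component $W$ of $W_1$ is built from boundedly many cells. So, as $m$ varies, there are only finitely many triples $(W,\gamma,W\cap\beta)$ up to homeomorphism. It suffices to show that each triple which is not taut occurs only for bounded $m$.

First, $W$ is irreducible, because $M$ is irreducible and no leaf lies in a ball.

Next, let $D$ be a compressing disc for $R_\pm$, and suppose $m>|D|$. Lift $D$ to $X$ and apply tightness at nearby levels. In the limit, $\partial D$ bounds a disc in its leaf. This disc does not lie in $R_\pm$, which contradicts (∗∗).

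So we may assume $R_\pm$ are incompressible. If a suture bounds a disc in $W$, then $W$ is a product ball, which is taut.

Otherwise, suppose that $R_+$, say, is not norm-minimizing. By the usual tubing along $\gamma$ and discarding of components, there is a surface $R'$ such that:

- $\partial R'$ consists of the cores of the annular sutures;
- $R'$ has no spheres or discs, and $\chi(R')>\chi(R_+)$;
- $R'$ cuts $W$ into a part $W'$ containing $R_+$ and a part containing $R_-$.

Adding a boundary-parallel torus if necessary, we may assume $W'$ misses $\partial M$.

Lift $W$ to some $V_b$, and add the preimage of $W'$ in this lift to $A_{b^+}$. By (∗∗), the new frontier has no spheres. Lemma 4.3 gives
$$0\le |R'|-|R_+|-m\big(\chi(R')-\chi(R_+)\big),$$
so $m\le|R'|$. Thus $W_1$ is taut for large $m$.

If $R_-$ were empty on a component, then $R_+$ would be closed and of norm zero. It would then be empty or a union of tori. Both are impossible, since $\Lambda$ is nonempty and has no torus leaf. The same holds with the signs exchanged.

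Finally, the annular sutures of the components of $W_1$ other than product balls are essential in their leaves. Decomposing $W_2$ along those in its interior leaves these components together with products. So $W_2$ is taut, because tautness pulls back under decomposition along product annuli [Ga1, Lemma 3.12]. ∎

*Proof of Theorem 4.1.* Take $m$ large, and let $W$ be the component of $W_2$ containing $\partial M$. We check the hypothesis of Theorem 2.4(b).

Let $V\subset W$ be an I-cobordism from $\partial M$ to a torus. If that torus is incompressible in $M$, it is boundary-parallel. Otherwise it compresses outside $V$, so the complement of $V$ is a solid torus. Then $\pi_1(W)$ surjects onto $\pi_1(M)$. But $\pi_1(W)$ fixes the value of a cusp, which contradicts hypothesis (1).

So for all but at most one slope $r$, Theorem 2.4 gives adapted foliations on $W(r)$ and on the other components of $W_2$. The first of these is transverse to the core.

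Each remaining component of $J$ with nonempty boundary is noncompact, so its boundary loops form part of a free basis of its fundamental group. The suspensions on the sutures therefore extend to foliations of the remaining products, transverse to the $I$-fibers. Together with $\Lambda$, we obtain a cooriented foliation of $M(r)$ transverse to the core.

Suppose some leaf meets no closed transversal. By the theorem of Novikov and Goodman [Go], it is a torus $\Sigma$. It misses the core and is not parallel to a leaf of $\Lambda$. So it lies in the interior of a component of $W_2$, where it meets a transverse arc from $R_-$ to $R_+$. Since $H_2(M)=0$, it separates $M$, and there are leaves of $\Lambda$ on both sides.

Normalize $\Sigma$ in the complement of $\Lambda$. An essential surgery would produce a sphere enclosing a leaf, which is impossible. So we obtain a normal torus with leaves on both sides. It is the vertex link, and the leaves on its cusp side lift to vertex links. This contradicts Proposition 4.4. So the foliation is taut. ∎

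*Proof of Theorem 1.2.* Point stabilizers in $\widetilde{PSL}_2(\mathbb R)$ are isomorphic to the group of increasing affine maps of the line, so they are solvable. The commuting elements $\rho(\mu)$ and $\rho(\ell)$ have translation number zero, so they have a common fixed point.

Suppose every such point is fixed by $\pi_1(M)$. Then the image lies in an affine group. If $\rho(\mu)$ is hyperbolic, the image fixes both fixed points of $\rho(\mu)$ in $\mathbb RP^1$, so it is abelian. Otherwise the dilation character vanishes on the generator $\mu$ of $H_1(M)$, and the image is again abelian. Both cases are excluded, so Theorem 4.1 applies. ∎

## 5. Examples and further questions

Throughout this section $M$ is a hyperbolic integral homology solid torus.

Theorem 1.2 applies to the irreducible representations constructed in [Wa, Theorem 4.1]. It also applies to the affine representation given by any positive real root of the Alexander polynomial. We now use Theorem 4.1 with actions that are not projective.

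Suppose a group acts on a tree, preserving a circular order on the directions at each branch point. Then the ends are circularly ordered, by reading the orientation of each triple at its median. The ends in each branch form an arc. This construction, and the idea of changing the local orders, are due to Calegari–Dunfield [CaD] and Boyer–Gordon–Hu [BGH].

Completing a countable, invariant, densely ordered set of ends gives an action on a circle. Since $H^2(M;\mathbb Z)=0$, circle actions of $\pi_1(M)$ lift to the line. If $\mu$ fixes a point of the circle, we can choose the lift so that $\operatorname{trans}(\mu)=0$.

### 5.1. Genus-one Seifert surfaces

The next result covers the hyperbolic manifolds of [Wa, Theorem 1.2]. It drops the assumption that the surface is free, and allows fibered pieces whose trace field has no real place.

**Corollary 5.1.** *Let $S\subset M$ be a genus-one Seifert surface, and let $N$ be $M(0)$ cut along the capped torus $\widehat S$. Suppose that $N$ is Seifert-fibered over an orientable hyperbolic orbifold, or is hyperbolic and fibers over the circle, or is hyperbolic with a real place in its trace field. Then $M$ is persistently foliar.*

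*Proof.* In each case $\pi_1(N)$ acts on a circle with solvable point stabilizers, and the boundary components of $\widetilde N$ embed equivariantly in this circle as a densely ordered set. In the three cases, use the Fuchsian action of the base, the circle at infinity of the fiber, and the real Galois conjugate of the holonomy.

This gives circular orders at the vertices of the Bass–Serre tree of $\widehat S\subset M(0)$. The meridian is hyperbolic on this tree. Complete the orbit of its attracting end $\xi$ to a circle.

A point of this circle determines an end of the tree, or a side of an edge, or a vertex together with a cut in its circular order. The stabilizer is metabelian in the first case, because edge groups are abelian. It is abelian in the second case and solvable in the third.

The group $\pi_1(S)$ fixes an edge, and so fixes a point of the circle. The longitude acts trivially on the circle and is a commutator in $\pi_1(S)$, so its lift is the identity. Thus a lift of $\xi$ is fixed by $\mu$ and $\ell$, but not by $\pi_1(M)$. Apply Theorem 4.1. ∎

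### 5.2. Fibered knots

Let $M$ fiber with fiber $S$ of genus $g$. Suppose the stable foliation of the monodromy has $n$ prongs at the puncture and $n_x$ prongs at each interior singularity $x$. Then
$$n+\sum_x(n_x-2)=4g-2 .$$

**Corollary 5.2.** *Suppose some monodromy-invariant set $\mathcal X$ of interior singularities has $\sum_{x\in\mathcal X}(n_x-2)=2g-1$. Then $M$ is persistently foliar. This holds in particular when $n=2g-1$. So the monodromy of a hyperbolic L-space knot never has exactly $2g-1$ boundary prongs.*

No condition is placed on the fractional Dehn twist coefficient.

*Proof.* The group $\pi_1(M)$ acts on the $\mathbb R$-tree dual to the lifted stable foliation. The branch points are the singularities and the cusps. At a cusp the directions are ordered like $\mathbb Z$. Attach a ray there, placed at infinity in this order.

With the planar orders, the ends of these rays are ordered like the cusps in $\partial\mathbb H^2$. Now reverse the order at every branch point over $\mathcal X$, and complete the set of cusps to a circle. The peripheral subgroup fixes its cusp, and $\pi_1(M)$ does not.

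Up to sign, $\operatorname{trans}(\ell)$ is the relative Euler number of the action on $S$. This is half the sum of the orientations of the $4g-2$ triangles in an ideal triangulation of $S$. Before the reversal, all these orientations are positive.

The prongs at a lift of $x$ determine $n_x$ ends of the tree dual to the lifted triangulation. The triangles whose median is this lift correspond to the $n_x-2$ trivalent vertices of the subtree spanned by these ends. So exactly $2g-1$ triangles change sign, and $\operatorname{trans}(\ell)=0$.

Cusp prongs cross every transversal in both directions, so every arc of the $\mathbb R$-tree has branches on both sides. Each point of the circle therefore determines a single point or end of the completed tree.

The free group $\pi_1(S)$ acts on the tree by isometries with trivial arc stabilizers, and only its peripheral elements are elliptic. So its stabilizers of points and ends are cyclic. Point stabilizers in $\pi_1(M)$ are therefore solvable, and Theorem 4.1 applies. ∎

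### 5.3. Further problems

Amenability enters only through Lemma 4.3, but that lemma is needed at every stage of the induction.

**Question 5.3.** Does Theorem 4.1 hold for every action on the line with a peripheral fixed point that is not a global fixed point?

The L-space conjecture predicts that the fillings obtained here have left-orderable groups. We have shown this only for the integral homology spheres among them.

**Question 5.4.** Can the given action of $\pi_1(M)$ be modified along $\Lambda$ to give an action of $\pi_1(M(r))$ on the line, for every nonexceptional slope $r$?

**Question 5.5.** Does every hyperbolic knot without nontrivial L-space surgeries admit an action as in Theorem 4.1?
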